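\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ass}[Thm]{Assumption}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{{\bf R}}
\newcommand{\HH}{{\mathscr H}}
\newcommand{\Sch}{{\mathscr S}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\Sym}{{\mathfrak S}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\begin{flushleft}
{\Large\bf CONTROLLABILITY OF ATOMS AND MOLECULES\\[3pt] BY HOMOGENEOUS ELECTROMAGNETIC FIELDS}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine when a system of $N$ quantum particles with Coulomb interactions is approximately controllable by spatially homogeneous fields. For every atom and molecule, electric and magnetic fields together approximate every unitary operator that commutes with the exchange of identical particles. This can be done in an arbitrarily short time, or else with arbitrarily weak fields. An electric field alone is never sufficient.
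\end{abstract}

\begin{flushleft}
{\em Keywords:} Quantum Control, Coulomb Systems, Pulsed Magnetic Fields, Hill's Equation\\
MSC[81Q93, 93B05]
\end{flushleft}

\section{Introduction}

The controllability of the Schr\"odinger equation was taken up by Huang, Tarn and Clark \cite{HTC}. Its basic question is whether external fields can bring an atom or a molecule from any state to any other. Exact controllability meets a general obstruction \cite{BMS}, so one asks for approximate controllability. There is now a large theory for Hamiltonians with discrete spectrum and for specially shaped control potentials. A real atom has continuous spectrum, singular interactions and identical particles, and laboratory fields are homogeneous on its scale. As far as we know, the question has remained open in this setting, even for hydrogen. We answer it here for all Coulomb systems.

We consider $N\ge1$ particles in $\R^3$ with masses $m_j>0$ and charges $q_j\ne0$. We also allow $M\ge0$ clamped nuclei with charges $Z_k\neq0$ at distinct points $R_k$. In an electric field $E\in\R^3$ and a magnetic field $B\in\R^3$ the Hamiltonian on $\HH=L^2(\R^{3N})$ is
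\begin{align}\label{H}
H(E,B)=\sum_{j=1}^N\frac{(p_j-q_jB\times x_j/2)^2}{2m_j}-E\cdot\sum_{j=1}^Nq_jx_j+V,
\end{align}
where $p_j=-i\nabla_j$ and
\[
V=I+W_R,\qquad I=\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|},\qquad W_R=\sum_{j,k}\frac{q_jZ_k}{|x_j-R_k|}.
\]
A {\em control} is a piecewise constant function $(E(t),B(t))$ on an interval $[0,T]$. Its propagator is a finite product
\[
U_{E,B}=e^{-it_nH(E_n,B_n)}\cdots e^{-it_1H(E_1,B_1)},\qquad t_k\ge0,\quad \textstyle\sum_k t_k=T .
\]
Particles with the same mass and charge form a {\em species}. Let $\Sym$ be the group of permutations that preserve every species. Each $U_{E,B}$ commutes with $\Sym$. The problem is whether this is the only constraint on the closure of the set of propagators.

We recall what is known. For a drift with discrete spectrum, approximate controllability holds under non-resonance conditions \cite{CMSB,BCS}. For a decaying potential, Mirrahimi \cite{Mi} approximately stabilized a bound state, starting from superpositions of bound states. A harmonic oscillator in an electric field is not controllable \cite{MR}. For regular potentials, control by an electric field needs a positive minimal time \cite{BCT}.

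The closest results are those of Beauchard and Pozzoli. In \cite{BP1} they prove small-time approximate controllability on $\R^d$ when the controls multiply $x_1,\dots,x_d$ and $e^{-|x|^2/2}$. In \cite{BP2} the controls multiply $|x|^2$ and a suitably chosen second potential. In both cases a non-quadratic control potential is at one's disposal. In \eqref{H} all the controlled terms are at most quadratic, and they act alike on all particles of a species. Everything else has to come from the Coulomb potential, which cannot be switched on or off.

Our starting point is Kawamoto's analysis \cite{Ka} of time-periodic magnetic fields, which builds on \cite{AK,Ko}. There the free propagator is written in terms of the solutions of Hill's equation. When the discriminant exceeds $2$ in absolute value, the monodromy operator is, up to a rotation, metaplectically conjugate to a dilation. In \cite{Ka} this leads to a Mourre estimate. We use the dilation as a control operation. The kinetic energy and the Coulomb potential scale with different powers, so dilations separate them and also speed both up. Since particles with different ratios $q_j/m_j$ obey different Hill's equations, we need the following simultaneous form of the hyperbolic monodromy.

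\begin{Lem}\label{Hill}
Let $\nu_1,\dots,\nu_r$ be distinct positive numbers and let $\lambda>0$. Put
\[
F(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad P_\nu(c)=\begin{pmatrix}1&0\\-c\nu&1\end{pmatrix}.
\]
There are $t_1,\dots,t_n\ge0$ and $c_1,\dots,c_n\ge0$ such that, for every $\nu\in\{\nu_1,\dots,\nu_r\}$,
\begin{align}\label{mono}
P_\nu(c_n)F(t_n)\cdots P_\nu(c_1)F(t_1)=\begin{pmatrix}\lambda^{-1}&0\\0&\lambda\end{pmatrix}.
\end{align}
\end{Lem}

The left side of \eqref{mono} is the monodromy matrix of Hill's equation with $n$ pulses per period,
\begin{align}\label{HillEq}
\zeta''(t)+\nu\sum_{k=1}^nc_k\,\delta(t-t_1-\dots-t_k)\,\zeta(t)=0 .
\end{align}
Its discriminant is $\lambda+\lambda^{-1}$.

One case has to be excluded. If $M=0$ and all the ratios $q_j/m_j$ are equal, the centre of mass decouples, as in Kohn's theorem \cite{Kohn}, and controllability fails (see the Appendix). We therefore make the following assumption.

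\begin{Ass}\label{A}
Either $M\ge1$, or the ratios $q_j/m_j$ are not all equal.
\end{Ass}

Every atom, ion or molecule with at least one electron satisfies it, whether its nuclei are clamped or not.

\begin{Thm}\label{T1}
Suppose Assumption \ref{A}. Let $U$ be a unitary operator on $\HH$ that commutes with $\Sym$, let $\psi_1,\dots,\psi_l\in\HH$, and let $\ep>0$. Then there are a control and a number $\theta\in\R$ such that
\[
\|e^{i\theta}U_{E,B}\psi_k-U\psi_k\|<\ep,\qquad k=1,\dots,l .
\]
Moreover, one may impose either of the following conditions.
\begin{enumerate}
\item[(i)] The duration of the control is any prescribed $T>0$.
\item[(ii)] $|E(t)|\le\beta$ and $|B(t)|\le\beta$ for all $t$, where $\beta>0$ is any prescribed number.
\end{enumerate}
\end{Thm}

A {\em symmetry sector} is the range of a minimal orthogonal projection of the group algebra of $\Sym$. The antisymmetric functions are an example. A sector is a copy of the multiplicity space of an irreducible representation, so the unitary operators commuting with $\Sym$ act transitively on its unit sphere. This gives the following.

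\begin{Cor}\label{Co}
Under Assumption \ref{A}, any unit vector of a symmetry sector can be steered arbitrarily close to any other, up to a phase, under either (i) or (ii). This includes the scattering states.
\end{Cor}

The magnetic field cannot be dispensed with, whatever time and field strength are allowed.

\begin{Thm}\label{T2}
Let $\varphi\in\HH$ and $\ep>0$. Every symmetry sector contains a unit vector $\psi$ such that
\[
|(\varphi,U_{E,0}\psi)|<\ep
\]
for all controls with $B\equiv0$, of any duration and any strength.
\end{Thm}

\begin{Rem}
The Zeeman term of a homogeneous field acts on the spins only. If it is included, the propagator is a tensor product, and the theorems describe its spatial factor. We obtain no bound on the duration in case (ii).
\end{Rem}

\begin{Rem}
Several ideas below come from earlier work. Reversing time by recurrence, and the semigroup argument for Lemma \ref{Hill}, go back to Jurdjevic and Sussmann \cite{JS}. Amplifying a Hamiltonian by squeezing was proposed in \cite{ABBCR}, and dilations produced by a quadratic control are used in \cite{BP2}. The limit that produces $|\nabla F|^2$ in \S4.3 is the saturation step of \cite{DN,CP}. The approximation by gradients there is an elementary case of \cite{Al}. The approximate solution in \S6 has the form introduced by Yafaev \cite{Ya}.
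\end{Rem}

\section{The cost of a Hamiltonian}

We put
\begin{align*}
&K=\sum_j\frac{p_j^2}{2m_j},\qquad H_0=K+V,\qquad D=\sum_jq_jx_j,\qquad \Lambda=\sum_j\frac{q_j}{2m_j}\,x_j\times p_j,\\
&Q_B=\sum_j\frac{q_j^2}{8m_j}|B\times x_j|^2,\qquad Q=\sum_j\frac{q_j^2}{2m_j}|x_j|^2 .
\end{align*}
Then
\begin{align}\label{split}
H(E,B)=H_0-E\cdot D-B\cdot\Lambda+Q_B,\qquad Q_{b_1}+Q_{b_2}+Q_{b_3}=Q/2
\end{align}
for every orthonormal basis $b_1,b_2,b_3$ of $\R^3$.

The following operators are essentially self-adjoint on the Schwartz space $\Sch$. We identify them with their closures.
\begin{itemize}
\item The operator \eqref{H}, with any choice of Coulomb terms, plus a real polynomial in $x$ of degree at most two. This is the theorem of Ikebe and Kato \cite{IK}.
\item Every real Weyl-ordered polynomial in $(x,p)$ of degree at most two. We call these {\em quadratic Hamiltonians}.
\item Multiplication by a real linear combination of Coulomb terms.
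\end{itemize}

All closures below are taken in the unitary group of $\HH$ with the strong topology, in which multiplication is continuous. For $T\ge0$ let
\[
\RR(T)=\bigcap_{T'>T}\overline{\{e^{i\theta}U_{E,B}\ :\ \theta\in\R,\ \text{the duration is at most }T'\}} .
\]
These sets are closed, and $\RR(T)\RR(T')\subset\RR(T+T')$. We say that a self-adjoint operator $A$ has {\em cost} $\kappa\ge0$ if $e^{-itA}\in\RR(\kappa t)$ for all $t\ge0$. Thus $H(E,B)$ has cost $1$. We call $A$ {\em free} if it has cost $0$, and {\em reversible} if both $A$ and $-A$ are free. Our aim is to show that every bounded self-adjoint operator commuting with $\Sym$ is free.

\begin{Lem}\label{rules}
\begin{enumerate}
\item[(a)] Let $A_i$ have cost $\kappa_i$ and let $a_i\ge0$. If the finite sum $\sum a_iA_i$ is essentially self-adjoint on a subspace of the common domain, then it has cost $\sum a_i\kappa_i$.
\item[(b)] Let $A_n$ have cost $\kappa_n\to0$. If $A_n\psi\to A\psi$ for all $\psi$ in a core of the self-adjoint operator $A$, then $A$ is free.
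\item[(c)] If $U,U^*\in\RR(0)$ and $A$ has cost $\kappa$, then $U^*AU$ has cost $\kappa$.
\item[(d)] A free operator with an orthonormal basis of eigenvectors is reversible.
\item[(e)] The reversible bounded operators form a real vector space closed under $i[\cdot,\cdot]$. So do the reversible quadratic Hamiltonians.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) is the Trotter--Chernoff product formula \cite{Ch}. In (b), the identity
\[
(A_n-i)^{-1}(A-i)\psi-\psi=(A_n-i)^{-1}(A-A_n)\psi
\]
gives strong resolvent convergence. Hence $e^{-itA_n}\to e^{-itA}$ strongly. Part (c) is clear.

In (d), simultaneous Diophantine approximation gives $t_n\to\infty$ with $e^{-it_nA}\to1$ strongly. Then $e^{itA}=\lim e^{-i(t_n-t)A}\in\RR(0)$.

For (e), apply (a), (b) and (c) to $\pm s^{-1}(e^{isA}A'e^{-isA}-A')$. As $s\downarrow0$, this tends to $\pm i[A,A']$ on $\Sch$.
\end{proof}

\begin{Lem}\label{pulse}
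For all $E,b\in\R^3$, the operator $E\cdot D$ is reversible, and $Q_b$ and $Q$ are free.
\end{Lem}

\begin{proof}
The operator $\tau H(E/\tau,b/\sqrt\tau)=\tau H_0-E\cdot D-\sqrt\tau\,b\cdot\Lambda+Q_b$ has cost $\tau$. It tends to $-E\cdot D+Q_b$ on $\Sch$ as $\tau\downarrow0$. Take $b=0$ or $E=0$, and use \eqref{split} for $Q$.
\end{proof}

\section{Hill's equation}

\subsection{Proof of Lemma \ref{Hill}}

Let $G=SL(2,\R)^r$, and let $e,f,h$ be the standard basis of $\mathfrak{sl}(2,\R)$. Put
\[
X=(e,\dots,e),\qquad Y=(-\nu_1f,\dots,-\nu_rf).
\]
The products in \eqref{mono} form the semigroup $\mathcal P\subset G$ generated by $\exp tX$ and $\exp tY$, $t\ge0$. We show that $\mathcal P=G$.

We have $[X,Y]=-(\nu_ih)_i$. Repeated brackets of this element with $X$ give $(\nu_i^ke)_i$ for all $k\ge0$. By Vandermonde's determinant we obtain $e$ in each factor separately. Brackets with $Y$ then give $h$ and $f$ in each factor. Thus $X$ and $Y$ generate the Lie algebra of $G$. A semigroup generated by the forward flows of Lie algebra generators has non-empty interior \cite{JS}, so this holds for $\mathcal P$ and for $\mathcal P^{-1}$.

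By the Lie product formula, $\overline{\mathcal P}$ contains $\exp t(X+Y)$ for $t\ge0$. Each component of this one-parameter group is periodic, so by recurrence $\overline{\mathcal P}$ contains it for $t<0$ as well. Since $-X=-(X+Y)+Y$ and $-Y=-(X+Y)+X$, it also contains $\exp(-tX)$ and $\exp(-tY)$. Hence $\overline{\mathcal P}=G$.

Finally, for $g\in G$ the set $g\mathcal P^{-1}$ has interior points, so it meets $\mathcal P$. Therefore $g\in\mathcal P\mathcal P\subset\mathcal P$. \qed

\subsection{Dilations}

Let $(S_\lambda\psi)(x)=\lambda^{3N/2}\psi(\lambda x)$. We run one period of \eqref{HillEq} very fast. The wave function then passes through foci, where the Coulomb potential is large, and we have to show that its total effect is still small.

\begin{Lem}\label{dil}
$S_\lambda\in\RR(0)$ for every $\lambda>0$.
\end{Lem}

\begin{proof}
Apply Lemma \ref{Hill} to the distinct values of $(q_j/m_j)^2$, and put $t_*=\sum t_k$. For $0<\tau\le1$ let
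\[
U^\tau=e^{-ic_nQ/\tau}e^{-i\tau t_nH_0}\cdots e^{-ic_1Q/\tau}e^{-i\tau t_1H_0}.
\]
By Lemma \ref{pulse}, $U^\tau\in\RR(\tau t_*)$. Let $U_0^\tau(t)$, $0\le t\le\tau t_*$, be the same evolution up to time $t$ with $H_0$ replaced by $K$. Let $U_0^\tau$ be the complete product.

Put $v_j=p_j/m_j$ and $\nu=(q_j/m_j)^2$. In the Heisenberg picture, $e^{-itK}$ and $e^{-icQ}$ act on $(x_j,v_j)$ by $F(t)$ and $P_\nu(c)$. The matrices $F(\tau t)$ and $P_\nu(c/\tau)$ are the conjugates of $F(t)$ and $P_\nu(c)$ by $\mathrm{diag}(\tau,1)$. This conjugation fixes the right side of \eqref{mono}. Hence $U^\tau_0$ acts on $x$ and $p$ as $S_\lambda$ does, and so it equals $S_\lambda$ up to a phase.

Let $Z_1,Z_2$ be the solutions of \eqref{HillEq} with initial data $(1,0)$ and $(0,1)$. Put
\[
\zeta_1(t)=Z_1(t/\tau),\qquad \zeta_2(t)=\tau Z_2(t/\tau).
\]
Between the pulses we have
\[
U_0^\tau(t)^*x_jU^\tau_0(t)=\zeta_1x_j+\zeta_2v_j,\qquad
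U_0^\tau(t)^*v_jU^\tau_0(t)=\zeta_1'x_j+\zeta_2'v_j,\qquad \zeta_1\zeta_2'-\zeta_1'\zeta_2=1 .
\]
For real $\gamma$, the operator $v_j-\gamma x_j$ is conjugate to $v_j$ by a quadratic phase. Hardy's inequality in the variable $x_j$ therefore gives
\[
\big\||x_j-a|^{-1}u\big\|\le2m_j\|(v_j-\gamma x_j)u\| .
\]
Here $a$ may be any fixed point, or $x_i$ with $i\neq j$. By the Wronskian relation,
\[
\min_\gamma|(\zeta_1',\zeta_2')-\gamma(\zeta_1,\zeta_2)|=(\zeta_1^2+\zeta_2^2)^{-1/2}.
\]
Hence $\|VU^\tau_0(t)\psi\|\le C_\psi\sum_\nu(\zeta_1^2+\zeta_2^2)^{-1/2}$ for $\psi\in\Sch$. Duhamel's formula yields
\[
\|U^\tau\psi-U^\tau_0\psi\|\le C_\psi\sum_\nu\int_0^{t_*}\frac{ds}{\sqrt{\tau^{-2}Z_1(s)^2+Z_2(s)^2}} .
\]
The integrand is at most $(Z_1^2+Z_2^2)^{-1/2}$, which is bounded on $[0,t_*]$. The function $Z_1$ is piecewise linear and has only finitely many zeros, because the Wronskian is $1$. By dominated convergence the right side tends to $0$ as $\tau\downarrow0$.
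\end{proof}

\subsection{Quadratic Hamiltonians}

We call the set of particles with a given ratio $q_j/m_j$ a {\em class}. A class is a union of species.

\begin{Lem}\label{quad}
The operator $K$ is reversible. For each class $c$, so are
\[
\sum_{j\in c}m_j|x_j|^2,\qquad \sum_{j\in c}(x_j\cdot p_j+p_j\cdot x_j),\qquad \sum_{j\in c}a\cdot p_j\quad(a\in\R^3).
\]
In particular, $\RR(0)$ contains the translations and the dilations of each class separately.
\end{Lem}

\begin{proof}
By Lemma \ref{dil}, the operator
\begin{align}\label{scale}
S_\lambda^*H_0S_\lambda=\lambda^2K+\lambda(I+W_{\lambda R})
\end{align}
has cost $1$. Divide it by $\lambda^2$ and let $\lambda\to\infty$. By Hardy's inequality the limit on $\Sch$ is $K$, so $K$ is free.

The harmonic oscillator $K+Q$ is then free, and it is reversible by Lemma \ref{rules}(d). Adding $K$ or $Q$ to $-(K+Q)$ shows that $Q$ and $K$ are reversible. By \eqref{split}, each $Q_b$ is reversible too. Next,
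\[
\tau\big(H(0,b/\tau)-Q_{b/\tau}\big)=\tau H_0-b\cdot\Lambda
\]
has cost $\tau$. Letting $\tau\downarrow0$ shows that $b\cdot\Lambda$ is reversible.

We now use Lemma \ref{rules}(e). Let $\omega_c\ne0$ be the ratio of the class $c$, and let $L^c=\sum_{j\in c}x_j\times p_j$. Then $2\Lambda=\sum_c\omega_cL^c$. Repeated commutators of its components give the components of $\sum_c\omega_c^kL^c$ for all $k\ge1$. Hence the components of each $L^c$ are reversible.

The commutators of these with $E\cdot D$ give $\sum_{j\in c}m_j\,a\cdot x_j$. A further commutator with $K$ gives $\sum_{j\in c}a\cdot p_j$.

The commutator of $L^c_3$ with $Q_{(1,0,0)}$ is a non-zero multiple of $F=\sum_{j\in c}m_jx_{j,1}x_{j,2}$, and
\[
[F,[K,F]]=\sum_{j\in c}m_j(x_{j,1}^2+x_{j,2}^2).
\]
Summing over the three coordinate planes gives $\sum_{j\in c}m_j|x_j|^2$. Its commutator with $K$ generates the dilations of the class.
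\end{proof}

\section{Multiplication operators}

Let $\fm$ be the set of real measurable functions on $\R^{3N}$ that are reversible as multiplication operators. It is a vector space. By dominated convergence it is closed under convergence almost everywhere, and hence under local convergence in measure. By Lemma \ref{quad} it is invariant under the translations and dilations of each class.

Let $\fl$ be the complex span of the reversible bounded operators. By Lemma \ref{rules} it is norm closed, closed under commutators and adjoints, and invariant under conjugation by $e^{itK}$. Its self-adjoint elements are reversible.

In this section we prove the following.

\begin{Thm}\label{mult}
Under Assumption \ref{A}, $\fm$ contains every real measurable $\Sym$-invariant function.
\end{Thm}

\subsection{The Coulomb potential}

\begin{Lem}\label{coul}
We have $I\in\fm$. If $M\ge1$, then also $\sum_jq_j|x_j|^{-1}\in\fm$.
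\end{Lem}

\begin{proof}
Subtract $\lambda^2K$ from \eqref{scale}, divide by $\lambda$, and translate all the particles by $\lambda a$. This shows that $I+W_{\lambda(R-a)}$ has cost $1/\lambda$. Here the nuclei are at the points $\lambda(R_k-a)$.

Let $\lambda\to\infty$. If $a$ is none of the $R_k$, all the nuclei go to infinity, and we find that $I$ is free. If $a=R_1$, we find that $I+Z_1\sum_jq_j|x_j|^{-1}$ is free.

Let $F$ be either of these two functions. The operator $K+Q+F$ is free and has compact resolvent, so it is reversible. Therefore $-F=-(K+Q+F)+(K+Q)$ is free.
\end{proof}

\subsection{One-body potentials}

For a species $s$ and a function $\phi$ on $\R^3$, put $n_s(\phi)=\sum_{j\in s}\phi(x_j)$. Test functions in this section are real.

\begin{Lem}\label{one}
Under Assumption \ref{A}, $n_s(\phi)\in\fm$ for every species $s$ and every $\phi\in C_0^\infty(\R^3)$.
\end{Lem}

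\begin{proof}
Let $c$ be the class containing $s$. We first show that
\[
W^c=\sum_{j\in c}q_j|x_j|^{-1}\in\fm .
\]
If $M\ge1$, start from the second function in Lemma \ref{coul} and translate the other classes to infinity.

If $M=0$, there is a class $c'\neq c$. Start from $I$ and translate all classes except $c$ and $c'$ to infinity, in different directions. Then do the same with $c'$ also sent to infinity. The difference of the two limits is
\[
\sum_{i\in c,\,j\in c'}\frac{q_iq_j}{|x_i-x_j|}\in\fm .
\]
Replace $x_j$ by $\ep x_j$ for $j\in c'$ and let $\ep\downarrow0$. The limit is $(\sum_{j\in c'}q_j)W^c$. The factor is not zero, because the charges in a class have the same sign. So $W^c\in\fm$ in both cases.

Now translate $c$ by $a$ and integrate against $-\Delta\phi(a)\,da/4\pi$. The Riemann sums converge in $L^1_{\rm loc}$. Since $q_j=\omega_cm_j$ in the class, we obtain $\sum_{j\in c}m_j\phi(x_j)\in\fm$. Pointwise limits then give
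\[
A=\sum_{j\in c}m_je^{i\xi\cdot x_j}\in\fl\qquad(\xi\in\R^3).
\]

It remains to separate the different masses within $c$. We have
\[
A_t:=e^{itK}Ae^{-itK}=\sum_{j\in c}m_je^{i\xi\cdot(x_j+tp_j/m_j)}\in\fl ,
\]
and the Weyl relations give
\[
[A_t,A_{-t}]=2i\sum_{j\in c}m_j^2\sin(t|\xi|^2/m_j)\,e^{2i\xi\cdot x_j}.
\]
For $\xi\ne0$, the functions $t\mapsto\sin(t|\xi|^2/m)$ with different $m>0$ are linearly independent. Hence $\sum_{j\in s}e^{2i\xi\cdot x_j}\in\fl$, and its real and imaginary parts lie in $\fm$. Fourier inversion completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{mult}}

Let $\Omega=\{x:x_i\ne x_j\text{ for }i\ne j\}$ and $\fm^\infty=\fm\cap C^\infty(\Omega)$. Put
\[
\Gamma(F,F')=\sum_jm_j^{-1}\nabla_jF\cdot\nabla_jF' .
\]
Let $F\in\fm^\infty$. The operators $\tau e^{iF/\sqrt\tau}Ke^{-iF/\sqrt\tau}$ are reversible. On $C_0^\infty(\Omega)$ they equal
\[
\sum_j\frac{(\sqrt\tau\,p_j-\nabla_jF)^2}{2m_j},
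\]
and they tend to $\Gamma(F,F)/2$ as $\tau\downarrow0$. The space $C_0^\infty(\Omega)$ is a core for this limit. By Lemma \ref{rules}(b) and polarization,
\begin{align}\label{Gamma}
F,F'\in\fm^\infty\quad\Longrightarrow\quad\Gamma(F,F')\in\fm^\infty .
\end{align}

We shall use the following fact. If $O\subset\R^3$ is a ball and $X\in C_0^\infty(O;\R^3)$, then $X$ is the limit in measure of gradients $\nabla f$ with $f\in C_0^\infty(O)$. To see this, cover the support of $X$ by small disjoint cubes. On the cube with centre $z$, let $f$ be $X(z)\cdot(x-z)$ times a cut-off that equals $1$ on all but a small fraction of the cube.

Apply \eqref{Gamma} with $F'=n_s(f)$ and pass to the limit. This shows that $\fm^\infty$ is invariant under the operators
\[
\partial^s_X=\sum_{j\in s}X(x_j)\cdot\nabla_j,\qquad X\in C_0^\infty(\R^3;\R^3).
\]

We claim that
\begin{align}\label{prod}
n_{s_1}(\phi_1)\cdots n_{s_k}(\phi_k)\in\fm^\infty
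\end{align}
for all species $s_1,\dots,s_k$ and all $\phi_l\in C_0^\infty(O_l)$, where the balls $O_l$ have disjoint closures. For $k=1$ this is Lemma \ref{one}.

Let $k=2$, and let $X,Y$ be supported in $O_1,O_2$. Since the supports are disjoint,
\[
\partial_X^{s_1}\partial_Y^{s_2}I=\sum_{i\in s_1,\,j\in s_2,\,i\ne j}q_iq_j\,X(x_i)\cdot J(x_i-x_j)Y(x_j),
\]
where $J_{\alpha\beta}(z)=-\partial_\alpha\partial_\beta|z|^{-1}$. The product $q_iq_j$ is the same non-zero constant in all the terms. Any $h\in C_0^\infty(O_1\times O_2)$ is a uniform limit of finite sums of products of test functions on $O_1$ and $O_2$. Hence
\[
\sum_{i\in s_1,\,j\in s_2,\,i\neq j}J_{\alpha\beta}(x_i-x_j)\,h(x_i,x_j)\in\fm .
\]
We have $\sum_{\alpha,\beta}J_{\alpha\beta}(z)^2=6|z|^{-6}$. Take $h(x,y)=|x-y|^6J_{\alpha\beta}(x-y)\phi_1(x)\phi_2(y)/6$ and sum over $\alpha,\beta$. This gives \eqref{prod} for $k=2$.

Suppose that \eqref{prod} holds for some $k\ge2$. For $f,f'\in C_0^\infty(O_k)$ put
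\[
F=n_{s_1}(\phi_1)\cdots n_{s_{k-1}}(\phi_{k-1})\,n_{s_k}(f),\qquad F'=n_{s_k}(f')\,n_{s_{k+1}}(\phi_{k+1}).
\]
Both lie in $\fm^\infty$. Because the balls are disjoint, $\Gamma(F,F')$ is a positive constant times
\[
n_{s_1}(\phi_1)\cdots n_{s_{k-1}}(\phi_{k-1})\,n_{s_k}(\nabla f\cdot\nabla f')\,n_{s_{k+1}}(\phi_{k+1}).
\]
Choose a ball $O\Subset O_k$ containing the support of $\phi_k$, and let $f'$ equal the first coordinate on $O$. Let $f\in C_0^\infty(O)$ vary so that $\nabla f\to(\phi_k,0,0)$ in measure. This proves \eqref{prod} for $k+1$.

Finally take $k=N$, and let $s_l$ be the species of the $l$-th particle. The product \eqref{prod} then equals
\[
\sum_{\sigma\in\Sym}\ \prod_{l=1}^N\phi_l(x_{\sigma(l)}).
\]
By a partition of unity and uniform approximation, $\fm$ contains the symmetrization of every function in $C_0^\infty(\Omega)$. Every invariant real measurable function is a limit almost everywhere of such symmetrizations. \qed

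\section{Controllability}

\subsection{Proof of Theorem \ref{T1}(i)}

By Theorem \ref{mult}, $\fl$ contains all bounded $\Sym$-invariant functions of $x$. By Lemma \ref{quad}, the oscillator $K+\frac12\sum m_j|x_j|^2$ is reversible. Its evolution over a quarter period takes $x_j$ to $p_j/m_j$. Hence $\fl$ also contains all bounded $\Sym$-invariant functions of $p$. In particular, it contains convolution by any invariant function in $C_0^\infty(\R^{3N})$.

For a bounded operator $A$ put $A^\Sym=\sum_{\sigma\in\Sym}\sigma A\sigma^{-1}$. Call $(a,b)\in\R^{3N}\times\R^{3N}$ {\em generic} if the points $\rho a-\sigma b$, with $(\rho,\sigma)\in\Sym^2$, are pairwise distinct and non-zero. The other pairs lie in a finite union of proper subspaces.

Fix a generic pair. Choose balls $O\ni a$ and $O'\ni b$ so small that the sets $\rho O-\sigma O'$ have pairwise disjoint closures and do not contain $0$. Choose an invariant $k\in C_0^\infty(\R^{3N})$ such that
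\[
k=1\ \text{ on }\ \rho O-\sigma O'\ \text{ if }\rho=\sigma,\qquad k=0\ \text{ on }\ \rho O-\sigma O'\ \text{ if }\rho\ne\sigma .
\]
Let $C\in\fl$ be convolution by $k$.

For real $\phi\in C_0^\infty(O)$ and $\phi'\in C_0^\infty(O')$, let $\Phi=\sum_\sigma\sigma\phi$ and $\Phi'=\sum_\sigma\sigma\phi'$. Let $\chi$ be the indicator function of $\bigcup_\sigma\sigma O$. Then $\chi\Phi=\Phi$ and $\chi\Phi'=\Phi\Phi'=0$. Hence $\fl$ contains
\[
A=-[\Phi,[\Phi',C]]=\Phi C\Phi'+\Phi'C\Phi
\qquad\text{and}\qquad
\tfrac12(A+[\chi,A])=\Phi C\Phi' .
\]
By the choice of $k$, the kernel of $\Phi C\Phi'$ is $\sum_\sigma(\sigma\phi)(x)(\sigma\phi')(y)$. That is,
\[
\big(|\phi\rangle\langle\phi'|\big)^\Sym\in\fl .
\]
The generic pairs form an open set of full measure. So the kernels $\phi(x)\phi'(y)$ obtained in this way span a dense subspace of $L^2(\R^{6N})$. As $\fl$ is norm closed, it contains every Hilbert--Schmidt operator that commutes with $\Sym$.

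Now let $U$ be a unitary operator commuting with $\Sym$. Write $U=e^{-iA}$ with $A$ bounded, self-adjoint and commuting with $\Sym$. Let $\Pi_n\to1$ be finite rank spectral projections of the oscillator above. They commute with $\Sym$, so $\Pi_nA\Pi_n$ is reversible. By Lemma \ref{rules}(b), $A$ is free. Thus $U\in\RR(0)$.

To obtain a prescribed duration $T$, apply this to $Ue^{iTH_0}$. There are controls of durations $\tau_n\to0$ whose propagators tend to this operator, up to phases. Precede them by the zero control for the time $T-\tau_n$. \qed

\subsection{Proof of Theorem \ref{T1}(ii)}

Let $\RR_\beta$ be the closure of the set of all $e^{i\theta}U_{E,B}$ with $|E|,|B|\le\beta$, of any duration. It is a closed semigroup. Call $A$ {\em admissible} if $e^{-itA}\in\RR_\beta$ for all $t\ge0$. Lemma \ref{rules} holds, with the same proof, when $\RR(0)$ is replaced by $\RR_\beta$, ``free'' is replaced by ``admissible'', and all costs are zero.

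Let $0<s\le\beta$. By \eqref{split}, the average of the six operators $H(0,\pm sb_k)$, $k=1,2,3$, is $H_0+s^2Q/6$. This operator is admissible and has compact resolvent, so its negative is admissible. Letting $s\downarrow0$ shows that $-H_0$ is admissible.

It follows that the quadratic Hamiltonians
\[
H(E,B)-H_0=-E\cdot D-B\cdot\Lambda+Q_B,\qquad |E|,|B|\le\beta,
\]
are admissible. Taking $B=0$ and rescaling gives $E\cdot D$ for all $E$. Taking $E=0$ and $B=sb$, dividing by $s$ and letting $s\downarrow0$ gives $b\cdot\Lambda$ for all $b$. Adding back $B\cdot\Lambda$ and rescaling gives $Q_b$ for all $b$.

By \eqref{split}, $H(E,B)$ is therefore admissible for all $E,B\in\R^3$. Hence $\RR(0)\subset\RR_\beta$, and (ii) follows from \S5.1. \qed

\section{Proof of Theorem \ref{T2}}

We construct an outgoing state that keeps spreading under every electric field. Use the coordinates $y_j=\sqrt{m_j}\,x_j$ and put $d=3N$. Then
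\[
H(E(t),0)=-\tfrac12\Delta+V(y)-F(t)\cdot y,\qquad F_j=q_jE/\sqrt{m_j}.
\]
We let the control start at a time $t_0\ge1$, to be chosen later. Define $c(t)\in\R^d$ and $\gamma(t)\in\R$ by
\[
c''=F,\qquad\gamma'=|c'|^2/2,\qquad c(t_0)=c'(t_0)=0,\quad\gamma(t_0)=0 .
\]
Let $V_t$ be obtained from $V$ by replacing each factor $|z|^{-1}$ by $(|z|^2+\ell^2)^{-1/2}$, where $\ell=t^{4/5}$. Fix $\chi\in C_0^\infty(\R^d)$ of norm one in the given sector, and put
\begin{align*}
&w(t,z)=\chi(z)e^{-iS(t,z)},\qquad S(t,z)=\int_{t_0}^tV_s(sz+c(s))\,ds,\\
&\Psi(t,y)=t^{-d/2}\exp\Big(ic'\cdot y-i\gamma+\frac{i|y-c|^2}{2t}\Big)\,w\Big(t,\frac{y-c}{t}\Big).
\end{align*}
The initial value $\psi=\Psi(t_0)$ is a unit vector of the sector, and it does not depend on the control. A direct calculation gives
\[
\|(i\partial_t-H(E(t),0))\Psi\|\le\|(V-V_t)(tz+c)\,\chi\|_{L^2_z}+\frac1{2t^2}\|\Delta_zw\|_{L^2_z}.
\]

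The constants below are independent of $t_0$ and of the control. The function $|z|^{-1}-(|z|^2+\ell^2)^{-1/2}$ has norm $C\ell^{1/2}$ in $L^2(\R^3)$. So the first term is at most $C(\ell/t^3)^{1/2}=Ct^{-11/10}$.

For the second term we use $|\nabla V_s|\le Cs^{-8/5}$ and $|\Delta V_s|\le Cs^{-12/5}$. These give
\[
|\nabla_zS|\le Ct^{2/5},\qquad|\Delta_zS|\le Ct^{3/5}.
\]
So the second term is at most $Ct^{-6/5}$.

By Duhamel's formula, every control on an interval $[t_0,t]$ satisfies
\[
\|U_{E,0}\psi-\Psi(t)\|\le Ct_0^{-1/10}.
\]
Also $|\Psi(t,y)|\le t_0^{-d/2}\|\chi\|_\infty$. Hence, for any $\tilde\varphi\in L^1\cap L^2$,
\[
|(\varphi,U_{E,0}\psi)|\le\|\varphi-\tilde\varphi\|+Ct_0^{-1/10}\|\tilde\varphi\|+t_0^{-d/2}\|\chi\|_\infty\|\tilde\varphi\|_{L^1}.
\]
Choose $\tilde\varphi$ close to $\varphi$, and then $t_0$ large. \qed

\appendix
\section{Model}

For electrons in the field of clamped nuclei there is only one value of $\nu$, and the pulses of Lemma \ref{Hill} are explicit. We have
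\[
F(t)P_\nu\big(1/(\nu t)\big)F(t)=\begin{pmatrix}0&t\\-1/t&0\end{pmatrix}.
\]
Two such blocks, with parameters $t_1$ and then $t_2$, form a period with monodromy matrix
\[
\mathrm{diag}(-t_2/t_1,\,-t_1/t_2).
\]
Its discriminant is $-(t_1/t_2+t_2/t_1)$. For $t_1\ne t_2$ this lies in the hyperbolic range studied in \cite{Ka}. Two periods give \eqref{mono} with $\lambda=(t_1/t_2)^2$.

We finally check that Assumption \ref{A} is necessary. Suppose that $M=0$ and that all the ratios $q_j/m_j$ are equal. Each of $K$, $\Lambda$ and $Q_B$ is then the sum of a centre of mass part and a relative part. The dipole $D$ involves only the centre of mass, and $V$ only the relative coordinates. So every propagator is a tensor product, and its centre of mass factor maps Gaussians to Gaussians.

The normalized Gaussians form a closed proper subset of the unit sphere of $L^2(\R^3)$. Every unitary operator acting on the centre of mass alone commutes with $\Sym$. One that maps a Gaussian to a non-Gaussian function cannot be approximated by propagators, so the conclusion of Theorem \ref{T1} fails.

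\end{document}
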